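# Global weak solutions for compressible two-phase flow with state-dependent viscosity, and the pressure-relaxation limit

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct global finite-energy weak solutions of the three-dimensional viscous one-velocity Baer–Nunziato system, for large data and every relaxation time. The viscosity tensor is bounded and elliptic. It may depend on the densities and on the volume fraction, and it may be arbitrarily anisotropic. The pressure laws need not be monotone. The result is new even for a single fluid: it gives weak solutions of the compressible Navier–Stokes equations for $\gamma\ge 9/5$ with density-dependent shear viscosity and no Bresch–Desjardins relation, and with no smallness of the anisotropy. For increasing pressure laws we also prove that, as the relaxation time tends to zero, weak solutions converge along subsequences to weak solutions of the two-fluid system with algebraic closure. This holds globally in time and for ill-prepared data.

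## 1. Introduction

### 1.1 The model

Let $\Omega\subset\mathbb R^3$ be a bounded Lipschitz domain, let $T>0$ be arbitrary, and put $\Omega_T=(0,T)\times\Omega$. The unknowns are the velocity $u$ and the state $U=(R,Q,\alpha)$, which consists of two partial densities and a volume fraction. Write
$$\rho=R+Q,\qquad \rho_+=R/\alpha,\qquad \rho_-=Q/(1-\alpha),\qquad p_\pm=p_\pm(\rho_\pm).$$
For a relaxation time $\varepsilon>0$, the system is
$$
\begin{aligned}
&\partial_tR+\operatorname{div}(Ru)=0,\qquad \partial_tQ+\operatorname{div}(Qu)=0,\qquad \partial_t\alpha+u\cdot\nabla\alpha=s(U)/\varepsilon,\\
&\partial_t(\rho u)+\operatorname{div}(\rho u\otimes u)+\nabla P(U)=\operatorname{div}(\mathbb A(U)\nabla u),\qquad u|_{\partial\Omega}=0 .
\end{aligned}\tag{1.1}
$$
The pressure, relaxation source, relaxation dissipation and internal energy are
$$P=\alpha p_++(1-\alpha)p_-,\qquad s=\alpha(1-\alpha)(p_+-p_-),\qquad D=\alpha(1-\alpha)(p_+-p_-)^2,$$
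$$H=\alpha H_+(\rho_+)+(1-\alpha)H_-(\rho_-),\qquad H_\pm(z)=z\int_1^z p_\pm(y)y^{-2}\,dy .$$
A state is *admissible* if $R=0$ when $\alpha=0$, and $Q=0$ when $\alpha=1$. The density of an absent phase is set to $0$. On inadmissible states we put $H=D=+\infty$.

Formally, $\varepsilon\to0$ enforces $p_+=p_-$. This gives the two-fluid system with algebraic closure.

### 1.2 Previous results

**Algebraic closure.** Weak solutions were constructed by Novotný–Pokorný [NP]. Wen [W] removed the domination condition between the densities for $\gamma_\pm\ge9/5$. Li, Lukáčová-Medviďová, Pokorný and Zatorska [LLPZ] proved weak–strong uniqueness.

**Pressure relaxation.** Chaudhuri–Pokorný–Zatorska [CPZ] constructed measure-valued solutions of (1.1). Burtea–Zatorska [BZ] recently obtained weak solutions for power laws with $\gamma_\pm\ge9/5$. Their homogenization argument produces the single value $\varepsilon=2\mu+\lambda$. The limit $\varepsilon\to0$ has been justified for strong solutions of related models, either near equilibrium or locally in time [BCT, Rel].

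In [NP, W, LLPZ, CPZ, BZ], the two fluids have the same constant isotropic viscosity. This restriction comes from the theory for one fluid.

**One fluid.** For constant isotropic viscosity, existence is due to Lions [L] for $\gamma\ge9/5$ and to Feireisl–Novotný–Petzeltová [FNP] for $\gamma>3/2$. The preprint [HPZ] reaches $\gamma>4/3$.

Bresch–Jabin [BJ] treat, on the torus, non-monotone pressures under a growth condition on $p'$, and *small* anisotropy for large $\gamma$. Bresch–Burtea [BB] treat anisotropy in the Stokes and stationary regimes.

For density-dependent shear viscosity, the large-data theory in three dimensions relies on the Bresch–Desjardins relation $\lambda=2(\rho\mu'-\mu)$; see [VY, BVY].

### 1.3 Results

For $G\in\mathbb R^{3\times3}$, let $G^\circ$ be its trace-free symmetric part. States range over $\mathcal U=\mathcal C\times[0,1]$. We assume the following.

**(H1)** The functions $p_\pm$ are continuous on $[0,\infty)$ and locally Lipschitz on $(0,\infty)$. They satisfy $p_\pm(0)=0$ and $cz^{\gamma_\pm}-C\le p_\pm(z)\le C(1+z^{\gamma_\pm})$, with $\gamma_\pm>1$ and $c>0$.

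**(H2)** Either $\gamma_\pm\ge9/5$ and $\mathcal C=[0,\infty)^2$, or $\gamma_+\ge9/5$ and $\mathcal C=\{0\le Q\le\Lambda R\}$ for some $\Lambda\in(0,\infty)$.

**(H3)** $\mathbb A(U)$ is a symmetric linear map of $\mathbb R^{3\times3}$ with $\mathbb A(U)G:G\ge c|G^\circ|^2$. It is bounded and continuous on $\mathcal U$, and locally Lipschitz on $\{\rho>0\}$. Its vacuum value $\mathbb A(0,0,\alpha)$ does not depend on $\alpha$.

For example, (H3) allows $\mathbb AG=2\mu(U)G^\circ+\zeta(U)(\operatorname{tr}G)I$ with $\mu\ge c$ and $\zeta\geq0$. One may take $\mu=\alpha\mu_++(1-\alpha)\mu_-$ for $\rho\ge\rho_*$, with arbitrary $\mu_\pm>0$ and $\rho_*>0$.

*Finite-energy data* are measurable maps $U_0:\Omega\to\mathcal U$ and $m_0:\Omega\to\mathbb R^3$ such that $m_0=0$ where $\rho_0=0$, and
$$E_0=\int_\Omega\Big(\frac{|m_0|^2}{2\rho_0}+H(U_0)\Big)<\infty .$$

A *weak solution* consists of $U:\Omega_T\to\mathcal U$ with $\rho\in L^2(\Omega_T)$, and $u\in L^2(0,T;H^1_0(\Omega))$, such that:

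- the scalar equations hold, with their data, against test functions in $C_c^\infty([0,T)\times\mathbb R^3)$, where $u\cdot\nabla f$ means $\operatorname{div}(fu)-f\operatorname{div}u$;
- the momentum equation holds, with datum $m_0$, against $C_c^\infty([0,T)\times\Omega)$;
- for a.e. $\tau$,
$$\int_\Omega\big(\tfrac12\rho|u|^2+H(U)\big)(\tau)+\int_0^\tau\!\!\int_\Omega\big(\mathbb A(U)\nabla u:\nabla u+D(U)/\varepsilon\big)\le E_0 .\tag{1.2}$$

**Theorem 1 (existence).** *Assume (H1)–(H3). For every $\varepsilon>0$ and all finite-energy data, (1.1) has a weak solution. If $\alpha_0\in\{0,1\}$ a.e., this solution satisfies $\alpha\in\{0,1\}$ a.e. on $\{\rho>0\}$.*

The last assertion gives weak solutions for two immiscible compressible fluids with different viscosities.

**Corollary 2 (one fluid).** *Let $p$ satisfy (H1) with $\gamma\ge9/5$, and let $\mathbb A=\mathbb A(\rho)$ satisfy (H3). Then*
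$$\partial_t\rho+\operatorname{div}(\rho u)=0,\qquad\partial_t(\rho u)+\operatorname{div}(\rho u\otimes u)+\nabla p(\rho)=\operatorname{div}(\mathbb A(\rho)\nabla u),\qquad u|_{\partial\Omega}=0$$
*has a finite-energy weak solution on $(0,T)$ for all finite-energy data.*

For the relaxation limit we also assume:

**(H4)** $p_\pm\in C^1(0,\infty)$ and $p_\pm'>0$.

For $R,Q>0$, let $\alpha_{\rm eq}(R,Q)$ be the unique solution of $p_+=p_-$. Put $\alpha_{\rm eq}=0$ if $R=0$, and $\alpha_{\rm eq}=1$ if $Q=0<R$. Let $P_{\rm eq},H_{\rm eq},\mathbb A_{\rm eq}$ be the values of $P,H,\mathbb A$ at $\alpha=\alpha_{\rm eq}$.

**Theorem 3 (relaxation limit).** *Assume (H1)–(H4). Let $(U_n,u_n)$ be any weak solutions with $\varepsilon_n\to0$ and the same finite-energy data. Along a subsequence:*

- *$(R_n,Q_n)\to(R,Q)$ in $L^q(\Omega_T)$ for $1\le q<2$, and $u_n\rightharpoonup u$ in $L^2H^1_0$;*
- *$\alpha_n\to\alpha_{\rm eq}(R,Q)$ a.e. on $\{\rho>0\}$, and $P(U_n)\to P_{\rm eq}(R,Q)$ in $L^1(\Omega_T)$.*

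*The limit solves the two continuity equations and the momentum equation with $P_{\rm eq}$, $\mathbb A_{\rm eq}$ and data $(R_0,Q_0,m_0)$. For a.e. $\tau$,*
$$\int_\Omega\big(\tfrac12\rho|u|^2+H_{\rm eq}\big)(\tau)+\int_0^\tau\!\!\int_\Omega\mathbb A_{\rm eq}\nabla u:\nabla u\le\int_\Omega\Big(\frac{|m_0|^2}{2\rho_0}+H_{\rm eq}(R_0,Q_0)\Big).\tag{1.3}$$

The initial pressures need not agree, yet the right side of (1.3) is the equilibrium energy. The entire excess is dissipated in the initial layer. For power laws and constant viscosities, the limit is therefore a bounded-energy weak solution in the sense of [LLPZ], with the energy inequality that their weak–strong uniqueness argument uses.

To my knowledge all three results are new. We do not treat degenerate or unbounded viscosities, and we do not lower the exponent $9/5$.

### 1.4 Method

The classical compactness proof uses a pointwise identity for the effective viscous flux $P-(2\mu+\lambda)\operatorname{div}u$. No such identity is available for general $\mathbb A(U)$. We replace it by two steps.

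1. Call a sequence *slow* if its material derivative is bounded. The inertial terms pass to the limit against test functions built from slow sequences. We test with the orthogonal projection of $\nabla u_n-\nabla u$ onto the closure of the slow sequences. This gives a pointwise coercive inequality for the covariance of pressure and divergence (Proposition 4.3). No $L^2$ bound on the pressures is needed.

2. We follow the Young measure of the states along individual trajectories of the limit flow. On almost every trajectory the mean density is bounded, so $|\nabla u|^2$ is integrable there. Gronwall's lemma then shows that the measure remains a Dirac mass.

Several ingredients come from earlier work. Lemma 4.2 adapts the commutator argument of Lions [L], and step 1 is a div–curl argument in the spirit of Murat and Tartar. Evolution equations for the Young measure appear in [H, PS]. Energy defects were used for anisotropic stresses in [BB], and weights along the flow in [BJ]. The use of $D$ to control the endpoints $\alpha=0,1$ also appears in [CPZ]. The approximation combines Leray's mollification with a mass sink, a device used in [CMZ].

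## 2. Preliminaries

We write $L^pL^q=L^p(0,T;L^q)$, $\Gamma=\max\gamma_\pm$ and $\rho\partial_\rho=R\partial_R+Q\partial_Q$. Functions on $\Omega$ are extended by zero. The kernel $j_\kappa$ is an even nonnegative spatial mollifier supported in $\{|x|\le\kappa\}$.

Fix a smooth concave nondecreasing function $\vartheta$ with $\vartheta(z)=z$ for $z\le1$ and $\vartheta$ constant for $z\ge2$. Put $\vartheta_M(z)=M\vartheta(z/M)$.

### 2.1 Standard tools

Besides Young measures and the Aubin–Lions–Simon lemma, we use the following.

**(T1) DiPerna–Lions [DL].** Let $v\in L^2H^1$ and $f\in L^p_{t,x}$, with $2\le p\le\infty$. Then $v\cdot\nabla(j_\kappa*f)-j_\kappa*(v\cdot\nabla f)\to0$ in $L^q_{\rm loc}$, where $1/q=1/2+1/p$. This justifies the chain and product rules for transport equations below.

**(T2) Calderón's commutator estimate [C, CM].** Let $K=\partial_i\partial_j\Delta^{-1}$ on $\mathbb R^3$, and let $1/q=1/2+1/p$ with $1<q<2$. Then
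$$\|\nabla(aKf-K(af))\|_q\le C\|\nabla a\|_2\|f\|_p.$$
The same bound holds for $K=j_\kappa*$, uniformly in $\kappa$, by Hölder's inequality.

**(T3) Bogovskii's operator [FN, Appendix].** There is a right inverse $\mathcal B$ of the divergence on mean-zero functions. It preserves $C_c^\infty(\Omega)$ and is bounded from $L^p$ to $W^{1,p}_0$ for $1<p<\infty$. Moreover, $\|\mathcal B\operatorname{div}F\|_p\le C\|F\|_p$ if $\operatorname{div}F\in L^2$ and $F$ has zero normal trace.

**(T4) Superposition principle [AC].** Let finite positive measures $\mu_t$ on $\mathbb R^d$ solve $\partial_t\mu+\operatorname{div}(\mathbf b\mu)=0$ with datum $\mu_0$, where $\mathbf b$ is Borel and $\iint|\mathbf b|\,d\mu_t\,dt<\infty$. Then there is a finite measure on absolutely continuous integral curves of $\mathbf b$ whose time marginal is $\mu_t$ for $t=0$ and for a.e. $t$.

Finally, let $\mathbb P=\nabla\Delta^{-1}\operatorname{div}$ be the orthogonal projection of $L^2(\mathbb R^3;\mathbb R^{3\times3})$ onto gradients. Plancherel's theorem gives Korn's inequality
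$$\|(\mathbb Pf)^\circ\|_2^2\ge\tfrac12\|\mathbb Pf\|_2^2.\tag{2.1}$$

### 2.2 The constitutive functions

**Lemma 2.1.**

(a) *On admissible states, $P,H\ge c\rho^{9/5}-C$, and $1+|P|$ is comparable to $1+|H|$.*

(b) *On admissible states, $|s|\le\sqrt D$ and $|P|\le C(1+\rho^\Gamma)+\sqrt D$.*

(c) *$D$ is lower semicontinuous on $\mathcal U$. The functions $P,H,s$ are continuous on each compact set $\mathcal K_M=\{\rho\le M,\ D\le M\}$. All four functions vanish at $\rho=0$.*

(d) *Let $\ell\subset\mathcal C$ be a ray from the origin. The set $O_\ell$ of admissible states over $\ell$ with $\rho>0$ is open in $\ell\times[0,1]$. On $O_\ell$, the functions $P,s,\mathbb A$ are locally Lipschitz, $H$ is $C^1$, and*
$$\rho\partial_\rho H=P+H,\qquad\partial_\alpha H=p_--p_+,\qquad s\,\partial_\alpha H=-D.$$
*The source $s$ vanishes at an admissible endpoint $\alpha\in\{0,1\}$. Near an inadmissible endpoint it points away from that endpoint, locally uniformly in $\rho>0$.*

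(e) *Under (H4), the set $\{D=0,\rho>0\}$ is the graph of $\alpha_{\rm eq}$. On $\{\rho>0\}$, $\alpha_{\rm eq}$ is continuous and is $C^1$ along rays, and $\rho\partial_\rho H_{\rm eq}=P_{\rm eq}+H_{\rm eq}$.*

*Proof.* Put $\tilde H_+=R^{\gamma_+}\alpha^{1-\gamma_+}$, $\tilde H_-=Q^{\gamma_-}(1-\alpha)^{1-\gamma_-}$ and $\tilde H=\tilde H_++\tilde H_-$. The functions $H_\pm$ are continuous, vanish at $0$, and obey the same two-sided bounds as $p_\pm$. Hence
$$c\tilde H-C\le P,\,H\le C(1+\tilde H).\tag{2.2}$$
Together with (H2), this gives (a).

If $\alpha\le1/2$, then $\rho_-\le2\rho$ and
$$|P-p_-|=\alpha|p_+-p_-|\le\sqrt{2\alpha D}.$$
This and the symmetric bound give (b). They also show that $\alpha p_+$, $\alpha H_+$ and $s$ tend to $0$ as $\alpha\to0$ in $\mathcal K_M$, and similarly at $\alpha=1$. The function $D$ is continuous for $0<\alpha<1$, vanishes at admissible endpoints, and tends to $\infty$ at inadmissible ones. This proves (c).

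Part (d) follows from $zH_\pm'-H_\pm=p_\pm$ and $p_\pm(\infty)=\infty$.

For (e), if $R,Q>0$, then $p_+-p_-$ decreases in $\alpha$ from $+\infty$ to $-\infty$ with negative derivative. The implicit function theorem applies, and $\partial_\alpha H=0$ at $\alpha_{\rm eq}$. On the coordinate rays, $\alpha_{\rm eq}$ is constant and is the only zero of $D$. Continuity of $\alpha_{\rm eq}$ follows because its graph is closed in $\{\rho>0\}$, by (c). ∎

### 2.3 A regularized system and the compactness theorem

Choose $k_0\geq1$ so that $P+H\ge\rho^{3/2}$ whenever $\rho^\Gamma\ge k_0$. For $\eta\ge0$ and $k\in[k_0,\infty]$, set
$$\omega=(\rho^\Gamma-k)_+,\qquad J=j_\eta*,\qquad v=Ju,\qquad\Omega^\eta=\{x\in\Omega:\operatorname{dist}(x,\partial\Omega)>2\eta\}.$$
Here $J=I$ if $\eta=0$, and $\omega=0$ if $k=\infty$. For $u\in L^2(0,T;H_0^1(\Omega^\eta))$, consider
$$
\begin{aligned}
&\partial_tR+\operatorname{div}(Rv)=-\omega R,\qquad\partial_tQ+\operatorname{div}(Qv)=-\omega Q,\qquad\partial_t\alpha+v\cdot\nabla\alpha=s/\varepsilon,\\
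&\partial_t(\rho u)+\operatorname{div}(\rho u\otimes v)+\omega\rho u=\operatorname{div}\big(\mathbb A\nabla u-(JP)I\big)\quad\text{in }(0,T)\times\Omega^\eta .
\end{aligned}\tag{2.3}
$$
Weak solutions are defined as before, with two changes. We require $\omega\in L^2(\Omega_T)$, and we add the nonnegative term $\omega(\frac12\rho|u|^2+P+H)$ to the dissipation in (1.2). System (1.1) is the case $(\eta,k)=(0,\infty)$.

Since $U\in L^2$, (T1) gives, for $b\in C^1_c(\mathcal U)$,
$$(\partial_t+v\cdot\nabla)b(U)=-(\operatorname{div}v+\omega)\rho\partial_\rho b+\varepsilon^{-1}s\,\partial_\alpha b,\qquad b(U)|_{t=0}=b(U_0).\tag{2.4}$$

**Theorem 2.2 (compactness).** *Assume (H1)–(H3). Let $(U_n,u_n)$ be weak solutions of (2.3) with parameters $(\eta_n,k_n,\varepsilon_n)$, and with $\omega_n$ bounded in $L^2(\Omega_T)$. Suppose their data converge in $L^1$ to finite-energy data $(U_0,m_0)$, and $E_{0,n}\to E_0$. Consider three regimes:*

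- **(I)** $\eta_n\to0$, $k_n=k<\infty$, $\varepsilon_n=\varepsilon$;
- **(II)** $\eta_n=0$, $k_n\to\infty$ *(the value $k_n=\infty$ is allowed)*, $\varepsilon_n=\varepsilon$;
- **(III)** $\eta_n=0$, $k_n=\infty$, $\varepsilon_n\to0$, *and (H4) holds.*

*Along a subsequence, $(R_n,Q_n)\to(R,Q)$ a.e., $u_n\rightharpoonup u$ in $L^2H^1_0$, and $\alpha_n\to\alpha$ weakly-$*$ and a.e. on $\{\rho>0\}$.*

*In (I) and (II), the limit is a weak solution with parameters $(0,k,\varepsilon)$ and $(0,\infty,\varepsilon)$ respectively, and it has the last property in Theorem 1. In (III), the conclusions of Theorem 3 hold.*

Sections 3–6 prove this theorem, which contains Theorem 3. From now on, $\omega$ without an index denotes the limiting sink. It equals $(\rho^\Gamma-k)_+$ in (I), and $0$ otherwise.

## 3. Bounds and weak limits

Write $m_n=\rho_nu_n$, $P_n=P(U_n)$, and so on. The energy inequality, (2.1) and Lemma 2.1(a) give uniform bounds on

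- $\rho_n$ in $L^\infty L^{9/5}$, and $P_n$ and $\rho_n|u_n|^2$ in $L^\infty L^1$;
- $u_n$ and $v_n$ in $L^2H^1_0$, and $m_n$ in $L^\infty L^{9/7}\cap L^2L^{18/13}$;
- $D_n/\varepsilon_n$, $\omega_n\rho_n^{3/2}$, $\omega_n\rho_n|u_n|^2$ and $\omega_nm_n$ in $L^1(\Omega_T)$.

**Lemma 3.1.** *$\rho_n$ is bounded in $L^2(\Omega_T)$, and $P_n$ is bounded in $L^r(\Omega_T)$ for some $r\in(1,2]$. In regime (I) one can take $r=2$.*

*Proof.* In (I), use $\rho_n^\Gamma\le k+\omega_n$ and Lemma 2.1(b).

In (II) and (III), drop the index $n$ and put $f=(1+\vartheta_M(\rho))^{1/5}$. This function is bounded in $L^\infty L^9$, uniformly in $M$ and $n$. By (2.4),
$$\partial_tf+\operatorname{div}(fu)=g,\qquad |g|\le Cf(|\operatorname{div}u|+\omega_n).$$
Thus $g$ is bounded in $L^2L^{18/11}$, and $fu$ is bounded in $L^2L^{18/5}$.

Let $w=\mathcal B(f-f_\Omega)$, where $f_\Omega$ is the spatial mean. By (T3) and Sobolev embedding,
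$$\|w\|_{L^\infty}+\|\nabla w\|_{L^\infty L^9}+\|\partial_tw\|_{L^2L^{18/5}}\le C.$$
Test the momentum equation with $\psi(t)w$, where $\psi\in C_c^\infty(0,T)$, $0\le\psi\le1$ and $\|\psi'\|_1\le2$. As in [FNP], this is justified by regularization: mollify $f$ in time, and approximate $f-f_\Omega$ boundedly a.e. by mean-zero functions in $C_c^\infty(\Omega)$.

The convective term is bounded because $\frac59+\frac13+\frac19=1$. The term $m\cdot\partial_tw$ is bounded because $\frac{13}{18}+\frac5{18}=1$. The other terms are bounded directly by the list above. Hence $\iint\psi Pf\le C$.

Since $P\ge-C$, letting $\psi\uparrow1$ and $M\to\infty$ gives
$$\iint(1+|P|)(1+\rho)^{1/5}\le C.$$
Lemma 2.1(a) now bounds $\rho$ in $L^2$. With $r=1+1/(5\Gamma)$, Lemma 2.1(b) gives $|P|^r\le C|P|(1+\rho)^{1/5}+C(1+D)$. ∎

Pass to a subsequence such that $u_n,v_n\rightharpoonup u$ in $L^2H^1_0$, and $U_n$ generates a Young measure $\nu_{t,x}$ on $\mathcal U$. Brackets $\langle\cdot\rangle$ denote integration against $\nu_{t,x}$. By lower semicontinuity,
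$$\langle\rho^2\rangle,\ \langle\omega^2\rangle,\ \langle D\rangle\in L^1(\Omega_T),\qquad\text{and }\langle D\rangle=0\text{ in (III)}.\tag{3.1}$$

Both $|\{U_n\notin\mathcal K_M\}|$ and $\iint\nu(\mathcal U\setminus\mathcal K_M)$ are $O(1/M)$. By Lemma 2.1(c), we may therefore treat $P,H,s$ as continuous functions when computing Young-measure limits. In particular, $\rho_n\rightharpoonup\bar\rho=\langle\rho\rangle$ and $P_n\rightharpoonup\bar P=\langle P\rangle$.

Put $S_n=\mathbb A_n\nabla u_n$ and $\Sigma_n=S_n-(J_nP_n)I$. We may assume that $S_n\rightharpoonup\bar S$ in $L^2$, so that $\Sigma_n\rightharpoonup\bar\Sigma=\bar S-\bar PI$ in $L^r$. We may also assume that $\omega_nm_n$ converges weakly-$*$ to a measure $\varpi$.

Locally in $\Omega$, the equations bound $\partial_t\rho_n$ and $\partial_tm_n$ in $L^1$ in time with values in a negative Sobolev space. The embedding $W^{1,15/8}\subset L^{9/2}$ is compact. By Aubin–Lions–Simon,
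$$\rho_n\to\bar\rho,\quad m_n\to m\qquad\text{in }L^2(0,T;W^{-1,15/7}_{\rm loc}(\Omega)),\tag{3.2}$$
and hence in $L^2H^{-1}_{\rm loc}$. It follows that $m=\bar\rho u$, that $\rho_nv_n\rightharpoonup\bar\rho u$, and that $m_n\otimes v_n\rightharpoonup m\otimes u$ in $L^{18/17}(\Omega_T)$.

The bound on $\omega_n\rho_n^{3/2}$ makes $\omega_n\rho_n$ equi-integrable in (I), and makes it tend to $0$ in $L^1$ in (II). Thus
$$\partial_t\bar\rho+\operatorname{div}(\bar\rho u)=-\langle\omega\rho\rangle,\qquad\bar\rho|_{t=0}=\rho_0,\tag{3.3}$$
$$\partial_tm+\operatorname{div}(m\otimes u)+\varpi=\operatorname{div}\bar\Sigma.\tag{3.4}$$

**Convention.** Let $W=U$ in regimes (I) and (II), and $W=(R,Q)$ in regime (III). In (III), (3.1) and Lemma 2.1(e) show that $P,H,\mathbb A$ agree $\nu$-a.e. with $P_{\rm eq},H_{\rm eq},\mathbb A_{\rm eq}$. We identify them with these functions of $W$. All terms containing $s\,\partial_\alpha$ are then absent.

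## 4. The covariance inequality

### 4.1 Slow sequences

Let $L_n=\partial_t+v_n\cdot\nabla$. A sequence $(f_n)$ of functions on $(0,T)\times\mathbb R^3$ is **slow** if

- $f_n$ is bounded in $L^\infty L^p$ for every $1<p<\infty$;
- $L_nf_n$ is bounded in $L^2L^q$ for every $1<q<2$.

Vector and matrix sequences are slow if their entries are.

**Lemma 4.1.** *Slow sequences form an algebra. It contains $\varphi$ and $\varphi\,b(W_n)$ for $\varphi\in C_c^\infty(\Omega_T)$ and $b\in C_c^1$. It is invariant under $\partial_i\partial_j\Delta^{-1}$ and under $(f_n)\mapsto(J_nf_n)$. Every slow sequence is relatively compact in $L^2(0,T;H^{-1}(\Omega))$.*

*Proof.* The first claim follows from the product rule and Hölder's inequality. The second follows from (2.4) and $|s|\le\sqrt D$. Note that $\partial_\alpha b=0$ in (III).

For $K=\partial_i\partial_j\Delta^{-1}$ or $K=J_n$,
$$L_nKf_n=K(L_nf_n+f_n\operatorname{div}v_n)-(Kf_n)\operatorname{div}v_n+\sum_l\partial_l[v_n^l,K]f_n .$$
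By (T2), the right side is bounded in $L^2L^q$. Finally, $\partial_tf_n$ is bounded in $L^2W^{-1,q}$, so Aubin–Lions gives the compactness. ∎

**Lemma 4.2.** *For every slow matrix sequence $(f_n)$ and every $\varphi\in C_c^\infty(\Omega_T)$,*
$$\lim_n\iint\varphi\,(\Sigma_n-\bar\Sigma):\mathbb Pf_n=0 .\tag{4.1}$$

*Proof.* It suffices to prove this along a further subsequence of any subsequence.

The fields $z_n=\Delta^{-1}\operatorname{div}f_n$ are bounded in $L^\infty W^{1,p}_{\rm loc}$ for all finite $p$, and
$$L_nz_n=\Delta^{-1}\operatorname{div}(L_nf_n+f_n\operatorname{div}v_n)+\sum_l[v_n^l,\partial_l\Delta^{-1}\operatorname{div}]f_n .$$
By (T2), $L_nz_n$ is bounded in $L^2W^{1,15/8}_{\rm loc}$. Hence $\partial_tz_n$ is bounded in $L^2L^5_{\rm loc}$, and we may assume that $z_n\to z$ locally uniformly.

Put $w_n=\varphi z_n$ and $w=\varphi z$. The sequence
$$L_nw_n=\varphi L_nz_n+(\partial_t\varphi+v_n\cdot\nabla\varphi)z_n$$
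is bounded in $L^2W^{1,15/8}$. Since $w_n\to w$ uniformly, its weak limit is $(\partial_t+u\cdot\nabla)w$.

The fields $w_n$ and $w$ are continuous and compactly supported. Their gradients lie in every $L^p$, $p<\infty$, and their time derivatives lie in $L^2L^5$. By mollification, they are admissible in (2.3), for large $n$, and in (3.4) respectively. Using (3.2),
$$\iint\Sigma_n:\nabla w_n=\iint m_n\cdot L_nw_n-\iint\omega_nm_n\cdot w_n\ \longrightarrow\ \iint m\cdot(\partial_t+u\cdot\nabla)w-\int w\cdot d\varpi=\iint\bar\Sigma:\nabla w .$$
Hence $\iint(\Sigma_n-\bar\Sigma):\nabla w_n\to0$. Now $\nabla w_n=\varphi\mathbb Pf_n+z_n\otimes\nabla\varphi$, and the last term converges uniformly. This gives (4.1). ∎

### 4.2 Testing with the slow part of the velocity gradient

Fix a free ultrafilter on $\mathbb N$, and let $\operatorname{Lim}$ denote the limit along it. Its only role is to assign limits to all bounded real sequences at once.

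Let $\mathcal L$ be the space of functions $F(t,x,W)$ with $\|F\|^2_{\mathcal L}=\iint\langle |F|^2\rangle<\infty$.

**Proposition 4.3.** *The function $\theta=P-\bar P$ belongs to $\mathcal L$. There is $e\in\mathcal L$ with $\langle e\rangle=0$ such that*
$$\operatorname{Lim}\iint F(t,x,W_n)(\operatorname{div}v_n-\operatorname{div}u)=\iint\langle Fe\rangle\tag{4.2}$$
*for every bounded Carathéodory function $F$. Moreover, a.e. in $\Omega_T$,*
$$\boxed{\ \langle Pe\rangle\ \ge\ c\,\langle e^2\rangle-C|\nabla u|^2\,\big\langle|\mathbb A-\langle\mathbb A\rangle|^2\big\rangle .\ }\tag{4.3}$$

*Proof.* **Step 1: a Hilbert space.** On bounded sequences in $L^2((0,T)\times\mathbb R^3)$, put $(f,g)=\operatorname{Lim}\iint f_ng_n$. Quotient by the null sequences and complete, to obtain a Hilbert space $\mathcal H$. Let $\mathcal S$ be the closure of the slow sequences, and let $\Pi$ be the orthogonal projection onto $\mathcal S$. Vectors and matrices are treated componentwise.

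Call $F=\sum_{j\le N}\varphi_j(t,x)b_j(W)$ *simple* if $\varphi_j\in C_c^\infty(\Omega_T)$ and $b_j\in C^1_c$. For simple $F$, the sequence $\iota F=(F(t,x,W_n))_n$ is slow, and $\|\iota F\|=\|F\|_{\mathcal L}$. Simple functions are dense among functions of $(t,x,W)$ in $L^p(dt\,dx\,d\nu)$ for $p<\infty$. So $\iota$ extends to an isometry $\iota:\mathcal L\to\mathcal S$.

Let $F$ be a bounded Carathéodory function of $(t,x,W)$, an entry of $\mathbb A$, or the truncation $\theta^M=\max(-M,\min(\theta,M))$. For simple $F'$ and $p<\infty$,
$$\lim_n\|F(t,x,U_n)-F'(t,x,W_n)\|_{L^p(\Omega_T)}^p=\iint\langle|F-F'|^p\rangle .$$
The case $p=2$ shows that $\iota F$ is represented by $(F(t,x,U_n))_n$. By density, constant sequences in $L^2(\Omega_T)$ lie in $\mathcal S$. The case $p=4$, with Hölder's inequality and Lemma 4.1, shows that multiplication by $\mathbb A_n$ preserves $\mathcal S$.

Thus $\mathbb P$, $J=(J_n)$, $\mathbb A=(\mathbb A_n)$ and multiplication by $\varphi\in C_c^\infty(\Omega_T)$ are bounded self-adjoint operators on $\mathcal H$ that preserve $\mathcal S$. **They therefore commute with $\Pi$.** Also, $J$ commutes with $\varphi$ on $\mathcal H$, because $\|[J_n,\varphi]\|_{L^2\to L^2}\le C\eta_n$.

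**Step 2: the pressure fluctuation is square integrable.** Let $S=(S_n)\in\mathcal H$. Since $J_n\bar P\to\bar P$ in $L^r$, identity (4.1) reads
$$(\varphi(S-\bar S),\mathbb Pf)=\operatorname{Lim}\iint(P_n-\bar P)\,J_n(\varphi\operatorname{tr}\mathbb Pf_n)\qquad\text{for slow }f.\tag{4.4}$$

In (I), $\theta\in\mathcal L$ by Lemma 3.1. In (II) and (III) we have $J_n=I$. Take $f=(\iota F)I$ with $F$ simple, and take $0\le\varphi\le1$ equal to $1$ on the $(t,x)$-support of $F$. Since $\operatorname{tr}\mathbb P(hI)=h$, we get
$$\Big|\iint\langle\theta F\rangle\Big|\le C\|F\|_{\mathcal L},$$
with $C$ independent of $F$. As $\theta\in L^r(dt\,dx\,d\nu)$, we may let $F\to\theta^M$ in $L^{r'}$, where $r'\geq2$. This gives
$$\|\theta^M\|_{\mathcal L}^2\le\iint\langle\theta\theta^M\rangle\le C\|\theta^M\|_{\mathcal L}.$$
Hence $\theta\in\mathcal L$.

For $1<r_1<r$, the truncations of $P_n-\bar P$ converge to it in $L^{r_1}$ as $M\to\infty$, uniformly in $n$. Also $\iota\theta^M\to\iota\theta$ in $\mathcal H$. So $\operatorname{Lim}\iint(P_n-\bar P)h_n=(\iota\theta,h)$ for every slow $h$. Now (4.4) becomes
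$$(\varphi(S-\bar S),\mathbb Pf)=(\iota\theta,J(\varphi\operatorname{tr}\mathbb Pf)).\tag{4.5}$$
Both sides are continuous in $f\in\mathcal H$. Hence (4.5) holds **for all $f\in\mathcal S$**.

**Step 3: the test function.** Define
$$g=\Pi\big((\nabla u_n-\nabla u)_n\big)\in\mathcal S,\qquad e=\iota^*(J\operatorname{tr}g)\in\mathcal L .$$
Since $J$ commutes with $\Pi$,
$$J\operatorname{tr}g=\Pi\big((\operatorname{div}v_n-\operatorname{div}u)_n\big).$$
This gives (4.2), and taking $F=F(t,x)$ there gives $\langle e\rangle=0$. By weak convergence, $g$ is orthogonal to constant sequences in $L^2(\Omega_T)$.

Slow sequences are relatively compact in $L^2H^{-1}$, while $u_n-u\rightharpoonup0$ in $L^2H^1_0$. Hence $\Pi((u_n-u)_n)=0$, and therefore
$$\varphi g=\Pi\big((\nabla(\varphi(u_n-u)))_n\big).$$
Since $\mathbb P$ commutes with $\Pi$, it follows that $\mathbb P(\varphi g)=\varphi g$.

Take $f=\varphi g$ in (4.5). The right side is
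$$(\iota(\varphi^2\theta),J\operatorname{tr}g)=\iint\varphi^2\langle\theta e\rangle=\iint\varphi^2\langle Pe\rangle .$$
On the left, write
$$S_n-\bar S=\mathbb A_n(\nabla u_n-\nabla u)+(\mathbb A_n-\langle\mathbb A\rangle)\nabla u+(\langle\mathbb A\rangle\nabla u-\bar S).$$

The last term is a constant sequence and contributes nothing. Since $\mathbb A$ commutes with $\Pi$, the first term contributes $(\mathbb A\varphi g,\varphi g)$. By (H3), (2.1) and $\mathbb P(\varphi g)=\varphi g$, this is at least $c\|\varphi g\|^2$. Young's inequality for the middle term now gives
$$\iint\varphi^2\langle Pe\rangle\ge c\|\varphi g\|^2-C\iint\varphi^2|\nabla u|^2\big\langle|\mathbb A-\langle\mathbb A\rangle|^2\big\rangle .$$
Finally, $\|\varphi e\|_{\mathcal L}\le\|J(\varphi\operatorname{tr}g)\|\le\sqrt3\|\varphi g\|$. Since $\varphi$ is arbitrary, (4.3) follows. ∎

We can now pass to the limit in (2.4) for $b=b(W)\in C_c^1$. The sequence $b(W_n)$ is compact in $L^2H^{-1}$, so $b(W_n)v_n\rightharpoonup\langle b\rangle u$. Using (4.2) for the terms containing $\operatorname{div}v_n$, we obtain
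$$(\partial_t+u\cdot\nabla)\langle b\rangle=\langle(b-\rho\partial_\rho b)e\rangle+\langle\mathcal Gb\rangle,\qquad\langle b\rangle|_{t=0}=b(W_0),\tag{4.6}$$
where
$$\mathcal Gb=-(\operatorname{div}u+\omega)\rho\partial_\rho b+\varepsilon^{-1}s\,\partial_\alpha b .$$
The right side of (4.6) belongs to $L^2(\Omega_T)$.

## 5. The Young measure is a Dirac mass

### 5.1 Trajectories

Fix Borel representatives of all functions.

**Lemma 5.1.** *There is a finite measure $\mathbf P$ on absolutely continuous curves $X:[0,\tau]\to\mathbb R^3$, with $\tau=\tau_X\le T$ and $\dot X=u(t,X)$. The law of $X(0)$ is $\rho_0\,dx$, and*
$$\int\!\!\int_0^{\tau}f(t,X(t))\,dt\,d\mathbf P=\iint\bar\rho f\qquad\text{for Borel }f\ge0.\tag{5.1}$$
*It has the following properties.*

(i) *Let $f$ be bounded, with bounded datum $f_0$. Suppose $(\partial_t+u\cdot\nabla)f=h\in L^1$ and $h\le g\in L^2$. Then for $\mathbf P$-a.e. $X$ and a.e. $t<\tau$,*
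$$f(t,X(t))\le f_0(X(0))+\int_0^tg(t',X(t'))\,dt'.$$
*Equality holds if $h=g$.*

(ii) *For $\mathbf P$-a.e. $X$, the function $\bar\rho(t,X(t))$ is essentially bounded on $(0,\tau)$.*

(iii) *If $F\in L^1(\Omega_T)$, then $F(t,X(t))\in L^1(0,\tau)$ for $\mathbf P$-a.e. $X$.*

*Proof.* Put $\sigma=\langle\omega\rho\rangle/\bar\rho$, with $\sigma=0$ where $\bar\rho=0$. On $\mathbb R^3\times\mathbb R$, define
$$\mu_t=\bar\rho(t,x)\exp(-z)\mathbf 1_{z>0}\,dx\,dz+\Big(\int_0^t\sigma\bar\rho\,dt'\Big)dx\,\delta_0(dz).$$
By (3.3), $\mu_t$ solves the conservative continuity equation with velocity $(u,-\sigma)\mathbf 1_{z>0}$. Apply (T4), and stop each curve when its nonincreasing $z$-component reaches $0$. This gives $\mathbf P$ and (5.1).

For (i), let $f_\kappa=j_\kappa*f$. By (T1),
$$(\partial_t+u\cdot\nabla)f_\kappa=j_\kappa*h+r_\kappa\le j_\kappa*g+r_\kappa,\qquad r_\kappa\to0\text{ in }L^2.$$
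Integrate this along the curves. Since $\bar\rho\in L^2$, the right side converges to $g$ in $L^1(\bar\rho\,dt\,dx)$. Also $f_\kappa\to f$ in that space, and $j_\kappa*f_0\to f_0$ in $L^1(\rho_0\,dx)$. We pass to the limit using (5.1). For the equality, apply the result to $\pm f$.

For (ii), apply (i) to $f=\vartheta_M(\log(1+\bar\rho))$ with $g=|\operatorname{div}u|$, and let $M\to\infty$. This gives
$$\log(1+\bar\rho(t,X(t)))\le\log(1+\rho_0(X(0)))+\int_0^\tau|\operatorname{div}u|(t',X(t'))\,dt' .$$
The right side is finite for a.e. $X$, because $\bar\rho\operatorname{div}u\in L^1$.

For (iii), (5.1) shows that $|F|/(1+\bar\rho)$ is integrable along a.e. curve. Now use (ii). ∎

### 5.2 Uniqueness along one trajectory

**Proposition 5.2.** *For a.e. $(t,x)$ with $\bar\rho(t,x)>0$, the measure $\nu_{t,x}$ is a Dirac mass.*

*Proof.* We evaluate all quantities at $(t,X(t))$ and write $d=\operatorname{div}u$. By Lemma 5.1, $\mathbf P$-a.e. curve has the following properties.

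- $U_0(X(0))$ is admissible and has positive density.
- $\bar\rho$ is bounded, and $|\nabla u|^2$, $\langle e^2\rangle$, $\langle\theta^2\rangle$, $\langle\rho^2\rangle$, $\langle\omega^2\rangle$, $\langle D\rangle$ lie in $L^1(0,\tau)$.
- Inequality (4.3) holds for a.e. $t$.
- For a.e. $t$ and all $b=b(W)\in C^1_c$,
$$\langle b\rangle(t)=b(W_0)+\int_0^t\big(\langle(b-\rho\partial_\rho b)e\rangle+\langle\mathcal Gb\rangle\big)\,dt'.\tag{5.2}$$

For the last property, apply Lemma 5.1(i) to (4.6) for a countable dense family of $b$, and then use density. Since $\langle e\rangle=0$, constants also satisfy (5.2).

Fix such a curve. **The constants below may depend on it.**

First we note that
$$\langle P^2\rangle\in L^1(0,\tau).\tag{5.3}$$
Indeed, the set $\{\rho\le2\bar\rho\}$ has $\nu$-measure at least $1/2$. On it, Lemma 2.1(b) gives $|\bar P|\le|\theta|+C+\sqrt D$. Averaging shows that $\bar P\in L^2(0,\tau)$, and (5.3) follows.

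Choose $\xi\in C_c^\infty(\mathbb R;[0,1])$ equal to $1$ near $0$. Put $\xi_M(\rho)=\xi(M^{-1}\log\rho)$, so that $|\rho\xi_M'|\le C/M$.

**Step 1: the composition is constant.** The function $b_0=(Q_0R-R_0Q)^2/\rho$, extended by $0$ at the vacuum, is homogeneous of degree one. Use $b=\xi_Mb_0$ in (5.2) and let $M\to\infty$. The integrands are dominated by $C\rho(|e|+|d|+\omega)$. We obtain
$$\langle b_0\rangle(t)=-\int_0^t\langle(d+\omega)b_0\rangle\le\int_0^t|d|\langle b_0\rangle .$$
Hence $\langle b_0\rangle=0$. So $\nu$ is carried by the ray $\ell$ through $(R_0,Q_0)$.

From now on we use the coordinates $W=(\rho,\alpha)$ over $\ell$. In regime (III) we use $W=\rho$ and put $O_\ell=(0,\infty)$.

**Step 2: a reference state.** Write $\mathcal G=\mathfrak F\cdot\nabla_W$, where $\mathfrak F(t,W)=(-(d+\omega)\rho,\ s/\varepsilon)$. Solve
$$\dot W^*=\mathfrak F(t,W^*),\qquad W^*(0)=W_0 .\tag{5.4}$$
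Since $d\in L^1(0,\tau)$ and $\omega\ge0$, the density $\rho^*$ is bounded above. It is then also bounded away from $0$. By Lemma 2.1(d), $\alpha^*$ stays away from inadmissible endpoints. So $W^*$ exists on $[0,\tau]$ and has compact range in $O_\ell$.

Choose $r_0>0$ so that the closed $r_0$-neighbourhood $K$ of this range, relative to the state space, lies in $O_\ell$.

**Step 3: the bounded variance.** Let $\beta$ be smooth, equal to $|z|^2$ near $0$, positive for $z\ne0$, and constant for $|z|\ge r_0$. Put
$$b(t,W)=\beta(W-W^*(t)),\qquad V=\langle b\rangle .$$
Then $b$ is comparable to $\min(1,|W-W^*|^2)$, and $b\ge c$ outside $K$. Consequently,
$$|F-F(W^*)|^2\le Cb\qquad\text{whenever $F$ is bounded, and Lipschitz on $K$}.\tag{5.5}$$

Identity (5.2) holds simultaneously for all translates $\beta(\cdot-Z)$. Its integrand is smooth in $Z$, with locally uniform integrable bounds. So the chain rule applies with $Z=W^*(t)$. Thus $V$ has an absolutely continuous representative with $V(0)=0$, and
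$$V'=\langle(b-\rho\partial_\rho b)e\rangle+\big\langle\nabla\beta(W-W^*)\cdot(\mathfrak F(t,W)-\mathfrak F(t,W^*))\big\rangle .$$
We have $|b-\rho\partial_\rho b|^2\le Cb$. On $K$, the Lipschitz constant of $\mathfrak F(t,\cdot)$ is at most $C(1+|d|)$. Hence
$$V'\le CV^{1/2}\langle e^2\rangle^{1/2}+C(1+|d|)V.\tag{5.6}$$

**Step 4: the energy away from the reference state.** Choose $C_0$ with $H+C_0\ge1$. Choose $\chi\in C_c^\infty(O_\ell;[0,1])$ equal to $1$ near $K$. Put
$$h=(1-\chi)(H+C_0)\mathbf 1_{\rho>0},\qquad Y=\langle h\rangle\ge0 .$$
Derivatives of $h$ are understood to be $0$ at $\rho=0$.

We claim that (5.2) holds for $h$. The functions $h_M=\xi_M(\rho)\vartheta_M(h)$ belong to $C^1_c$, because $h\to\infty$ at inadmissible states. By Lemma 2.1,
$$|h_M|+|\rho\partial_\rho h_M|\le C(1+|P|),\qquad|s\,\partial_\alpha h_M|\le C(1+D).$$
So the integrands in (5.2) are dominated by
$$C(1+|P|)(|e|+|d|+\omega)+C(1+D).$$
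This is integrable by (5.3), and dominated convergence proves the claim. Thus $Y$ is absolutely continuous, with $Y(0)=0$.

Since $\rho\partial_\rho H=P+H$, and $P=0$ at the vacuum,
$$h-\rho\partial_\rho h=-P+\pi,\qquad\pi=\chi P+(1-\chi)C_0\mathbf 1_{\rho>0}+(H+C_0)\rho\partial_\rho\chi .$$
The function $\pi$ is bounded and equals $P$ on $K$. By (5.5) and $\langle e\rangle=0$,
$$\langle\pi e\rangle=\langle(\pi-\pi(W^*))e\rangle\le CV^{1/2}\langle e^2\rangle^{1/2}.$$

For $\rho>0$,
$$\mathcal Gh=-(1-\chi)\big[(d+\omega)(P+H)+D/\varepsilon\big]-(H+C_0)\,\mathcal G\chi ,$$
where the term $D/\varepsilon$ is absent in (III). Here $\omega(P+H)\ge0$ and $D\ge0$. Also $(1-\chi)|P+H|\le Ch$, by Lemma 2.1(a). The last term vanishes on $K$ and is bounded by $C(1+|d|)$. Therefore $\mathcal Gh\le C(1+|d|)(h+b)$, and
$$Y'\le-\langle Pe\rangle+CV^{1/2}\langle e^2\rangle^{1/2}+C(1+|d|)(V+Y).\tag{5.7}$$

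**Step 5: conclusion.** By (5.5),
$$\big\langle|\mathbb A-\langle\mathbb A\rangle|^2\big\rangle\le\big\langle|\mathbb A-\mathbb A(W^*)|^2\big\rangle\le CV.$$
Add (5.6) and (5.7), and insert (4.3):
$$(V+Y)'\le-c\langle e^2\rangle+CV^{1/2}\langle e^2\rangle^{1/2}+C(1+|\nabla u|^2)(V+Y)\le C(1+|\nabla u|^2)(V+Y).$$
The coefficient is integrable on $(0,\tau)$, and $(V+Y)(0)=0$. By Gronwall's lemma, $V=0$.

Thus $W=W^*(t)$ holds $\nu_{t,X(t)}$-a.e., for a.e. $t$. In (III), $\alpha$ is then determined by Lemma 2.1(e). The proposition now follows from (5.1). ∎

In regimes (I) and (II), if $\alpha_0(X(0))\in\{0,1\}$, then $\alpha^*$ in (5.4) is constant. By (5.1),
$$\alpha_0\in\{0,1\}\text{ a.e.}\quad\Longrightarrow\quad\langle\alpha\rangle\in\{0,1\}\text{ a.e. on }\{\bar\rho>0\}.\tag{5.8}$$

## 6. Proof of Theorem 2.2

### 6.1 The equations and the energy

Let $U$ now denote the barycentre of $\nu$. Where $\bar\rho=0$, the measure $\nu$ is carried by the vacuum. By Proposition 5.2, after extraction, $(R_n,Q_n)\to(R,Q)$ a.e., and $\alpha_n\to\alpha$ a.e. on $\{\rho>0\}$.

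The vacuum values of $\mathbb A,P,H,s$ do not depend on $\alpha$. So $\mathbb A_n,P_n,H_n,s_n$ converge in measure to their values at $U$. Lemma 3.1 then gives the strong convergences stated in Theorem 3. We also get $\bar P=P(U)$ and $\bar S=\mathbb A(U)\nabla u$.

By Vitali's theorem, $\sqrt{\omega_n\rho_n}\to\sqrt{\omega\rho}$ in $L^2$. Hence $\sqrt{\omega_n\rho_n}\,u_n\rightharpoonup\sqrt{\omega\rho}\,u$ in $L^2$, and $\omega_nm_n\rightharpoonup\omega\rho u$ in $L^1$. The continuity and momentum equations therefore pass to the limit, with their data.

In (I) and (II), we have $\theta=0$ and $\mathbb A=\langle\mathbb A\rangle$ $\nu$-a.e., including in the vacuum. So (4.3) gives $e=0$. By (4.2), $\alpha_n\operatorname{div}v_n$ converges weakly to $\alpha\operatorname{div}u$ along the ultrafilter. Also $\alpha_nv_n\rightharpoonup\alpha u$, because $\alpha_n$ is compact in $L^2H^{-1}$. Hence the equation for $\alpha$ holds on all of $\Omega_T$.

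For the energy inequality, integrate it against a nonnegative function of $\tau$. In $L^2$,
$$\sqrt{\rho_n}\,u_n\rightharpoonup\sqrt\rho\,u,\qquad\mathbb A_n^{1/2}\nabla u_n\rightharpoonup\mathbb A(U)^{1/2}\nabla u.$$
Weak lower semicontinuity handles the quadratic terms, and Fatou's lemma handles the others. Together with (5.8), this proves the theorem in (I) and (II).

### 6.2 The initial layer

In (III), the same lower semicontinuity argument gives (1.3), once we show that for every $\tau>0$,
$$\liminf_n\int_0^\tau\!\!\int_\Omega D_n/\varepsilon_n\ \ge\ \int_\Omega\big(H(U_0)-H_{\rm eq}(R_0,Q_0)\big).\tag{6.1}$$

The set $\mathcal O=\{0<D<\infty\}$ is open in $\mathcal U$. On it, $p_--p_+$ is continuous and has the sign of $\alpha-\alpha_{\rm eq}$. Choose $q_j\in C_c^\infty(\mathcal O)$ such that $\lambda_j=q_j/(p_--p_+)$ satisfies $0\le\lambda_j\le1$ and $\lambda_j\to1$ pointwise on $\mathcal O$. Set
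$$b_j(U)=\int_{\alpha_{\rm eq}(R,Q)}^\alpha q_j(R,Q,a)\,da\ \ge0 .$$
The function $q_j$ vanishes near the vacuum and near the graph of the continuous function $\alpha_{\rm eq}$. So the lower limit of integration can locally be replaced by a constant. Hence $b_j\in C^1_c(\mathcal U)$.

Moreover, $b_j=0$ on $\{D=0\}$, and $s\,\partial_\alpha b_j=-\lambda_jD\ge-D$. Integrating (2.4) gives, for a.e. $t<\tau$,
$$\int_0^\tau\!\!\int_\Omega D_n/\varepsilon_n\ge\int_\Omega b_j(U_{0,n})-\int_\Omega b_j(U_n(t))-C_j\sqrt t .$$
By (3.1), $b_j(U_n)\to0$ in $L^1(\Omega_T)$. Average over $t\in(0,t_0)$, let $n\to\infty$, and then let $t_0\to0$. The left side of (6.1) is thus at least $\int_\Omega b_j(U_0)$.

Since $\partial_\alpha H=p_--p_+$, Fatou's lemma as $j\to\infty$ gives (6.1). This completes the proofs of Theorems 2.2 and 3. ∎

## 7. Construction of solutions

**Lemma 7.1.** *Let $\eta>0$ be small and $k<\infty$. Let $U_0$ be smooth on $\overline\Omega$, with $R_0,Q_0>0$, $0<\alpha_0<1$ and $\rho_0^\Gamma\le k$ there. Let $m_0\in L^2$. Then (2.3) has a weak solution. Its norm $\|\omega\|_{L^2}$ is bounded in terms of $E_0$, independently of $\eta$ and $k$.*

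*Proof.* **Transport.** Suppose $u$ is supported in $\overline{\Omega^\eta}$, with $\|u\|_{L^2L^2}\le N_0$. Then $v=Ju$ is bounded in $L^2(0,T;C^3)$ and is supported in a fixed compact subset of $\Omega$. Solve the three scalar equations along its characteristics.

The ratio $Q/R$ is constant along characteristics, so $U$ takes values in $\mathcal U$. As in Step 2 of Proposition 5.2, $U$ remains in a compact subset of $\{R,Q>0,\ 0<\alpha<1\}$. The coefficients are Lipschitz on this set. Gronwall's lemma therefore bounds $\nabla U$ in $L^\infty$ and $\partial_tU$ in $L^2L^\infty$. For two velocities it gives
$$\|U(t)-\tilde U(t)\|_\infty\le C\int_0^t\|u-\tilde u\|_2 .$$
These bounds depend on the velocity only through $N_0$.

**Galerkin approximation.** Let $X_N\subset C_c^\infty(\Omega^\eta;\mathbb R^3)$ be increasing finite-dimensional spaces whose union is dense in $H_0^1(\Omega^\eta)$. Seek $u_N(t)\in X_N$ such that
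$$\int\rho_N(\partial_tu_N+v_N\cdot\nabla u_N)\cdot w+\int\mathbb A(U_N)\nabla u_N:\nabla w=\int P(U_N)\operatorname{div}Jw\qquad(w\in X_N).$$
Here $U_N$ is transported by $v_N=Ju_N$. The initial value $u_N(0)$ is the $L^2(\rho_0\,dx)$-projection of $m_0/\rho_0$.

By the Lipschitz estimate above, the contraction principle gives a local solution. Lemma 2.1(d) gives
$$\partial_tH+\operatorname{div}(Hv)=-P\operatorname{div}v-\omega(P+H)-D/\varepsilon .$$
Adding its integral to the Galerkin equation with $w=u_N$ gives the energy identity, with initial energy at most $E_0$. So the solution exists on $[0,T]$, and $N_0$ is independent of $N$.

**The sink.** The function $Z(\rho)=\int_0^\rho\omega(z)z^{-1}dz$ satisfies $0\le Z\le\omega$ and $Z(\rho_0)=0$. Moreover,
$$\frac d{dt}\int Z(\rho_N)+\int\omega_N^2=\int(Z(\rho_N)-\omega_N)\operatorname{div}v_N .$$
Hence $\|\omega_N\|_{L^2}\le\|\operatorname{div}v_N\|_{L^2}$, which is bounded by the energy.

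**The limit $N\to\infty$.** Along a subsequence, $U_N\to U$ uniformly by Arzelà–Ascoli, and $u_N\rightharpoonup u$ in $L^2H^1_0$. The densities are bounded below, so $u_N$ is bounded in $L^\infty L^2$.

For each $w\in\bigcup X_N$, the functions $t\mapsto\int\rho_Nu_N\cdot w$ are equicontinuous. Hence $u_N\to u$ in $C_{\rm weak}([0,T];L^2)$, and so $v_N\to Ju$ uniformly, together with its spatial derivatives. All terms in (2.3) pass to the limit. The energy inequality and the bound on $\omega$ follow by lower semicontinuity. ∎

**Proof of Theorem 1.** For data as in Lemma 7.1, let $\eta\to0$. Regime (I) of Theorem 2.2 gives a solution with parameters $(0,k,\varepsilon)$. By Fatou's lemma, it obeys the same bound on $\|\omega\|_{L^2}$.

Now take general finite-energy data. Fix a constant state $U_\sharp\in\mathcal U$ with $R_\sharp,Q_\sharp>0$ and $\alpha_\sharp=1/2$. Put
$$U_{0,n}=(1-\tfrac1n)\,j_{1/n}*U_0+\tfrac1nU_\sharp,\qquad m_{0,n}=\sqrt{\rho_{0,n}}\,\frac{m_0}{\sqrt{\rho_0}},$$
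where the last quotient is $0$ in the vacuum. These data converge in $L^1$, and they have the same kinetic energy as the original data.

We check that the internal energies converge. The functions $\tilde H_\pm$ from (2.2) are convex, so
$$\tilde H_\pm(U_{0,n})\le j_{1/n}*\tilde H_\pm(U_0)+C/n.$$
By (2.2), $H(U_{0,n})$ is equi-integrable. It also converges a.e. to $H(U_0)$. This is clear where $0<\alpha_0<1$. Where $\alpha_0=0$, it follows from the displayed bound and $|\alpha H_+(\rho_+)|\le C(\alpha+\tilde H_+)$. The case $\alpha_0=1$ is symmetric. Hence $E_{0,n}\to E_0$.

Choose finite $k_n\ge\max(n,k_0,\sup\rho_{0,n}^\Gamma)$, and take the solutions with parameters $(0,k_n,\varepsilon)$ and data $(U_{0,n},m_{0,n})$ constructed above. Regime (II) of Theorem 2.2 gives a weak solution of (1.1) with the stated properties. ∎

**Proof of Corollary 2.** Apply Theorem 1 with $p_\pm=p$, $\mathbb A(U)=\mathbb A(R+Q)$, $R_0=\rho_0$, $Q_0=0$ and $\alpha_0=1$. Conservation of mass gives $Q=0$. On $\{\rho>0\}$ we have $\alpha\in\{0,1\}$, and admissibility forces $\alpha=1$. Hence $P=p(\rho)$ and $H=H_+(\rho)$ a.e. ∎
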